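\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\m}{\mathfrak m}
\newcommand{\bv}{\mathbf v}
\newcommand{\br}{{\bar\rho}}
\newcommand{\fl}{\mathrm{fl}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\lb}{[\![}
\newcommand{\rb}{]\!]}
\newcommand{\lp}{(\!(}
\newcommand{\rp}{)\!)}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}

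\title[Murphy's Law for Crystalline Deformation Rings]{Murphy's Law for Crystalline Deformation Rings and Pseudodeformation Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a universality theorem for the singularities of crystalline deformation rings with Hodge--Tate weights in $\{0,1,2\}$. For every prime $p>864$, every complete intersection singularity of finite type over $\F_p$ is, up to smooth factors, the special fiber of such a ring, and every singularity of finite type is a retract of one. When $p$ is large compared with the size of the defining equations, three-dimensional representations suffice. The same singularities occur on crystalline pseudodeformation spaces. The weights are irregular and the base fields are highly ramified.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
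Let $K/\Q_p$ be finite, let $\cO$ be the ring of integers of a large $p$-adic field, and let $\br:G_K\to\GL_d(\cO/\m_\cO)$ be continuous. For each Hodge type $\bv$, Kisin \cite{Kis08} constructed the reduced $\cO$-flat quotient $R^\bv_\br$ of the framed deformation ring whose $\bar\Q_p$-points are the crystalline lifts of type $\bv$. He proved that $R^\bv_\br[1/p]$ is regular. Wang-Erickson \cite{WE18} placed these rings in algebraic families, descended them to pseudodeformation rings $R^\bv_{\bar D}$, and proved that $R^\bv_{\bar D}[1/p]$ is normal and Cohen--Macaulay. (His construction needs an algebraization hypothesis when $\bar D$ has multiplicities; a construction without it is given in \cite[\S3]{AHTW}.) These results concern the generic fiber, whereas modularity lifting and the Breuil--M\'ezard conjecture depend on the integral structure.

Without a Hodge-theoretic condition, the framed deformation rings are normal complete intersections \cite{BIP}. With such a condition, the integral structure is understood in special cases. For weights in $\{0,1\}$ there are partial resolutions modeled on affine Schubert varieties \cite{Kis09}. For $d=3$ and weights $(0,1,2)$ at every embedding, Bartlett, Le Hung and Levin \cite{BLL} recently constructed a normal partial resolution, when $p\geq5$ and $3\mid e(K/\Q_p)$. On the other hand, $R^\bv_\br$ need not be Cohen--Macaulay \cite{San14}, and the local models for tamely potentially crystalline rings need not be normal or unibranch \cite{LLHLM23}. This leaves open the question of which singularities occur. We show that they are universal, in the sense of Mn\"ev \cite{Mne88} and Vakil \cite{Vak06}, once the weight $2$ is allowed. Regularity of the generic fiber restricts the form that such a statement can take.

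Call two complete local algebras over a base ring \emph{stably isomorphic}, written $R\sim R'$, if $R\lb x_1,\dots,x_a\rb\cong R'\lb y_1,\dots,y_b\rb$ for some $a,b$. Let $\F$ be a finite field of characteristic $p$ and put $A=\F\lb t\rb$. For an algebra $S$ over a discrete valuation ring, $S^\fl$ denotes its quotient by torsion. A \emph{Jacobian germ} is a non-zero ring
\[
B=\bigl(A\lb x_1,\dots,x_N\rb/(f_1,\dots,f_c)\bigr)^\fl,\qquad f_i\in A[x_1,\dots,x_N],
\]
such that the $f_i$ and the $c\times c$ minors of $\partial f/\partial x$ generate an ideal of $A\lb x\rb$ containing a power of $t$. An \emph{$n$-approximation of $A$} is the ring of integers $\cO$ of a $p$-adic field, together with a non-zero element of $\m_\cO$, also written $t$, and a local homomorphism $A\to\cO/t^n$ sending $t$ to $t$.

\begin{thmA}
Let $p>864$, let $B$ be a Jacobian germ, and let $n\geq1$. There are a finite extension $K/\Q_p$, an $n$-approximation $\cO$ of $A$, a representation $\br:G_K\to\GL_d(\cO/\m_\cO)$, and a Hodge type $\bv$ with weights in $\{0,1,2\}$, such that
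\[
R^\bv_\br/t^n\ \sim\ B\otimes_A\cO/t^n
\]
as $\cO/t^n$-algebras. If the $f_i$ have degree at most $\delta$ and $p>6\bigl(\binom{N+\delta}{\delta}+c\bigr)^2$, then one may take $d=3$, and the hypothesis $p>864$ is not needed.
\end{thmA}

The case $n=1$ has the following consequences.

\begin{thmB}
Let $p>864$, and let $Z$ be the completed local ring of a finite type $\F$-scheme at an $\F$-point. In each case below there is a crystalline deformation ring with weights in $\{0,1,2\}$ whose special fiber is stably isomorphic to $\tilde Z\otimes_\F\F'$ for a finite field $\F'$, where $\tilde Z$ is as described.
\begin{enumerate}
\item If $Z$ is a complete intersection, $\tilde Z=Z$.
\item If $Z$ is reduced and equidimensional, $\Spec Z$ is a union of irreducible components of $\Spec\tilde Z$.
\item For arbitrary $Z$, there are local homomorphisms $Z\to\tilde Z\to Z$ with composite the identity.
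\end{enumerate}
One may take $d=3$ if $p$ is large in terms of the number of variables and the number and degrees of the equations defining $Z$. Moreover, for each $j\geq1$ and all sufficiently large $p$, some three-dimensional $\br$ and some $\bv$ with weights in $\{0,1,2\}$ have $\dim R^\bv_\br-\operatorname{depth}R^\bv_\br=j$.
\end{thmB}

Part (1) cannot hold for all $Z$, because the special fiber of $R^\bv_\br$ is equidimensional. Part (3) is Murphy's law up to retraction in the sense of \cite{Jel20}. Since the $R^\bv_\br$ are versal rings for the crystalline stacks of \cite{EG23}, these theorems also describe singularities of those stacks.

Call two Noetherian local rings \emph{equisingular} if they have local homomorphisms to a third which are flat with geometrically regular closed fiber.

\begin{thmC}
Let $p,B,n$ be as in either assertion of Theorem A. There are $K,\cO,\bv$ as there, an absolutely irreducible residual pseudorepresentation $\bar D$ of $G_K$, and a prime $\mathfrak q$ of $R^\bv_{\bar D}/t^n$, such that $(R^\bv_{\bar D}/t^n)_{\mathfrak q}$ and $B\otimes_A\cO/t^n$ are equisingular. In the case of the second assertion, $\bar D$ has dimension three.
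\end{thmC}

The field $K$ depends on $B$, and $\bv$ is trivial at most embeddings. We prove nothing about regular weights, and the method does not reach small primes.

Universality was known for deformation rings of arbitrary profinite groups \cite{Dor16,EM16}, and partially for everywhere unramified deformation rings of number fields \cite{Ior}. In those problems one has great freedom in choosing the group. Our freedom lies in the positions of the conjugates of a uniformizer of $K$. Suppose that the weights jump by $2$ at the embeddings given by the roots of a polynomial $P$. The crystalline condition then requires a certain differential $P\xi\,du$ to be exact. In characteristic $p$ this imposes linear conditions on $\xi$, and we can prescribe them by choosing $P$. A cluster of $p$ further embeddings turns these linear conditions into arbitrary quadratic equations.

\subsection{Summary Outline}
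Section 2 contains commutative algebra. In Section 3 we define explicit schemes over $A$ and prove that every Jacobian germ occurs on one of them; this is the main new argument. The schemes are equal characteristic versions of charts on Bartlett's degenerations of products of flag varieties \cite{Bar24}. Section 4 shows that they model crystalline deformation rings modulo $t^n$. There we follow \cite{LLHLM18,LLHLM23} in using normal forms for Kisin modules and approximating the monodromy condition. We concentrate the Hodge type over one embedding of the residue field, as in \cite{KR09}, and take $K$ close to a field of characteristic $p$, as in \cite{Del84}. Section 5 proves Theorems A, B and C.

\section{Jacobian Systems and Quadratic Algebras}

\subsection{Jacobian Systems}
Let $S=\mathfrak o\lb x_1,\dots,x_N\rb$, where $\mathfrak o$ is $A$ or an approximation of $A$. A column $f\in\m_S^{\oplus c}$ is \emph{Jacobian of level $\ell$} if $t^\ell$ lies in the ideal generated by the $f_i$ and the $c\times c$ minors of $\partial f/\partial x$. At each prime of $S[1/t]$ containing them, the $f_i$ are then part of a regular system of parameters. In particular, $(S/(f))^\fl$ is reduced.

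The next lemma is a form of the approximation theorems of \cite{Tou68,Elk73}.

\begin{lem}\label{lem:stable}
If $f$ is Jacobian of level $\ell$ and $f^*\equiv f\pmod{t^{2\ell+1}}$, then $S/(f)\cong S/(f^*)$ as $\mathfrak o$-algebras.
\end{lem}
\begin{proof}
By Cramer's rule there is a matrix $G$ over $S$ with $(\partial f/\partial x)G=(t^\ell+hf)\cdot1_c$, where $h$ is a row vector. For a column $y\in S^c$, Taylor expansion gives
\[
f(x+t^{\ell+1}Gy)=(1+t^{\ell+1}yh)f+t^{2\ell+1}\bigl(y+t\,q(y)\bigr),
\]
where $q$ is a $t$-adically convergent power series in $y$ over $S$. Write $f^*=f+t^{2\ell+1}g$. The map $y\mapsto(1+t^{\ell+1}yh)g-t\,q(y)$ is a $t$-adic contraction. For its fixed point, the automorphism $x\mapsto x+t^{\ell+1}Gy$ sends $f$ to $(1+t^{\ell+1}yh)f^*$.
\end{proof}

\begin{lem}\label{lem:transplant}
Let $f$ be a Jacobian system in $A\lb x\rb$, put $B=(A\lb x\rb/(f))^\fl$, and let $n\geq1$. There is $n'\geq n$ with the following property. If $\cO$ is an $n'$-approximation of $A$ and $\tilde f\in\cO\lb x\rb^c$ agrees with $f$ modulo $t^{n'}$, then $\tilde f$ is Jacobian and
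\[
(\cO\lb x\rb/(\tilde f))^\fl/t^n\cong B\otimes_A\cO/t^n.
\]
\end{lem}
\begin{proof}
Let $f$ have level $\ell$, and let $t^a$, with $a\geq1$, kill the torsion of $A\lb x\rb/(f)$. Take $n'\geq\max(2\ell+1,a+n)$. Then $\tilde f$ has level $\ell$.

The ring $\mathfrak A=W(\F)\lb t,y\rb/(p-t^ay)$ is regular with parameters $y,t$, and $\mathfrak A/y=A$. It maps to $\cO$ by $y\mapsto p/t^a\in t^n\cO$. Lift $f$ to $f^W$ over $W(\F)\lb t,x\rb$. By Lemma \ref{lem:stable} we may assume that $\tilde f$ is the image of $f^W$. Let $\mathfrak B$ be $\mathfrak A\lb x\rb/(f^W)$ modulo its $t$-power torsion.

A relation $t^ah=\sum b_if_i$ in $A\lb x\rb$ lifts to a relation $t^a(h^W-yw)=\sum b_i^Wf_i^W$. So every torsion element of $A\lb x\rb/(f)$ lifts to a torsion element, and $\mathfrak B/y=B$. At a prime of $\mathfrak A\lb x\rb[1/t]$ containing $y$ and $f^W$, these elements form a regular sequence, by the Jacobian condition. Hence $y$ is a non-zero-divisor on $\mathfrak B[1/t]$, and so on $\mathfrak B$. Thus $y,t$ is $\mathfrak B$-regular, and $\mathfrak B$ is flat over $\mathfrak A$.

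It follows that $\mathfrak B\otimes_{\mathfrak A}\cO$ is a flat quotient of $\cO\lb x\rb/(\tilde f)$ with the same generic fiber. It is therefore $(\cO\lb x\rb/(\tilde f))^\fl$. Reduce modulo $t^n$.
\end{proof}

\subsection{Dilatations}
Let $\sigma$ be a positive power of $t$, let $S=A\lb x\rb$, and let $I\subsetneq S$ be an ideal containing $\sigma$. A \emph{$\sigma$-dilatation of $S/I$} is the completion of $S[I/\sigma]\subset S[1/t]$ at a maximal ideal which lies over $\m_S$ and has residue field $\F$. If $I=(\sigma,g_1,\dots,g_c)$, then $S[I/\sigma]=(S[y]/(g_i-\sigma y_i))^\fl$.

\begin{lem}\label{lem:dil}\leavevmode
\begin{enumerate}
\item Up to stable isomorphism, the set of $\sigma$-dilatations of $S/I$ depends only on the stable isomorphism class of the $A$-algebra $S/I$.
\item If $f$ defines a Jacobian germ $B$, has level $\ell$, and $t^{2\ell+1}\mid\sigma$, then some $\sigma$-dilatation of $S/(f,\sigma)$ is stably isomorphic to $B$.
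\end{enumerate}
\end{lem}
\begin{proof}
Replacing $(S,I)$ by $(S\lb w\rb,IS\lb w\rb)$ adds variables to each dilatation. So does replacing it by $(S\lb w\rb,(I,w))$, because $S\lb w\rb[I/\sigma,w/\sigma]$ has the same $t$-adic completion as the polynomial ring over $S[I/\sigma]$ in the variables $w/\sigma$. Given two presentations $S\to Z\leftarrow S'$, the presentation $S\hat\otimes_AS'\to Z$ is obtained from each by the second operation and a change of variables. This proves (1).

For (2), complete at $y=0$. The result is $(A\lb x,y\rb/(f-\sigma y))^\fl$, which is isomorphic to $B\lb y\rb$ by Lemma \ref{lem:stable}.
\end{proof}

\subsection{Quadratic Algebras}
A \emph{quadratic algebra of size $r$}, where $r\geq2$, is a quotient $\Lambda$ of the free algebra $A\langle X_1,\dots,X_{r-1}\rangle$ by polynomials of degree at most two which are linearly independent modulo $t$. We write $\Rep^{\square,m}_\Lambda$ for the $A$-scheme of homomorphisms $\Lambda\to M_m$.

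\begin{prop}\label{prop:quadratic}
Let $Z=A\lb x_1,\dots,x_N\rb/(\sigma,f_1,\dots,f_c)$ be non-zero, where the $f_i$ are polynomials of degree at most $\delta$ and $N,\delta\geq1$. After enlarging $\F$, the ring $Z$ is stably isomorphic to the completed local ring of $\Rep^{\square,m}_\Lambda\otimes A/\sigma$ at an $\F$-point, where $\Lambda$ is a quadratic algebra of size $r$. One may require either
\begin{enumerate}
\item $m=1$ and $r=\binom{N+\delta}{\delta}+c$, or
\item $r=12$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Take a generator $X_\mu$ for each non-constant monomial $\mu$ of degree at most $\delta$, and further generators $Y_1,\dots,Y_c$. Impose $X_\mu=X_{\mu'}X_{\mu''}$ for one factorization of each $\mu$ of degree at least two. Each $f_i$ becomes an affine-linear form $\ell_i$ in the $X_\mu$. Impose $\ell_i=Y_i^2$ and $Y_i=0$. These relations are independent modulo $t$.

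(2) We first present $Z$ as the completed local ring at an $\F$-point of a system of equations over $A/\sigma$ of the two types
\begin{equation}\label{eq:types}
v_iv_j=v_k,\qquad v_i+v_j=v_k+t .
\end{equation}
Adjoin a variable for a generator of $\F/\F_p$, subject to its minimal polynomial. This does not change the completed local ring, and lets us assume that all coefficients lie in $\F_p[t]$. The constants $0$ and $1$ are given locally by $v^2=v$, and $t$ by $v+v=v+t$. The equation $v_i+v_j=v_k$ is equivalent to the pair $v_i+v_j=v'+t$, $v_k+0=v'+t$. An equality is written $v_i\cdot1=v_j$. Introducing a variable for each intermediate sum and product gives the required system. We may assume that every variable occurs in it.

Let $\Lambda$ have the eleven generators $h,h_1,h_2,s_1,s_2,e_1,e_2,x,y,z,w$. The relations say that $h$ commutes with $h_1,h_2,e_1,e_2,x$, and that
\begin{gather*}
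s_ih=h_is_i,\quad e_i^2=e_i,\quad s_1x=xs_1,\quad s_2x=ys_2,\quad s_2y=zs_2,\\
xy=w,\quad e_1(w-z)=0,\quad e_2(x+y-z-t)=0.
\end{gather*}
Each relation contains a quadratic monomial occurring in no other.

A \emph{cell} is a pair consisting of an equation \eqref{eq:types} and one of its three positions; it carries the variable in that position. Let $m$ be the number of cells, index rows and columns by cells, and enlarge $\F$ so that $|\F|\geq m$. Define an $\F$-point of $\Rep^{\square,m}_\Lambda$ as follows.
\begin{itemize}
\item $h$ is diagonal with distinct entries.
\item $x$ is diagonal, its entry at a cell being the value of the variable there.
\item $s_1$ is a permutation matrix whose cycles are the sets of cells carrying the same variable.
\item $s_2$ permutes the three cells of each equation cyclically, in such a way that the entries of $y$ and $z$ at the first cell are those of $x$ at the second and third.
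\item $e_1$ and $e_2$ are the projections onto the first cells of the equations of the first and second type.
\end{itemize}
The other generators are determined by the relations.

In a deformation of this point, $h$ is diagonalized by a unique matrix which lifts $1$ and has diagonal entries $1$. The other entries of this matrix are free variables, so we may assume that $h$ is diagonal. Then $h_i,e_i,x$ are diagonal and the $e_i$ are constant. The relation $s_ih=h_is_i$ forces $s_i$ to be a monomial matrix of the same shape as before, and determines $h_i$. The entries of $h$ and the non-zero entries of $s_1,s_2$ are free. The remaining relations say exactly that the entries of $x$ give a solution of \eqref{eq:types}.
\end{proof}

\section{Universality of the Local Models}

\subsection{The Models}
Let $P,Q\in A[u]$ be monic, of positive degree, and congruent to powers of $u$ modulo $t$. Assume that $PQ$ is separable over $\F\lp t\rp$. Consider the affine space of triples $(X,Y,Z)$ of $m\times m$ matrices of polynomials in $u$ with
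\begin{equation}\label{eq:degrees}
\deg X<\deg P^2Q,\qquad\deg Y<\deg Q,\qquad\deg Z<\deg P^2Q^2 .
\end{equation}
Write $\partial=d/du$.

\begin{defn}
The scheme $M=M(P,Q,m)$ is the $A$-flat closure of the locus
\begin{equation}\label{eq:model}
\partial X\equiv0\pmod P,\qquad\partial Z\equiv(\partial X)Y\pmod{PQ}.
\end{equation}
\end{defn}

Let $\mathbf F$ be the system of coefficients of the two remainders in \eqref{eq:model}. It is Jacobian at every $\F$-point of $M$. Indeed, its derivative with respect to $(X,Z)$ is block triangular, with constant diagonal blocks $X\mapsto\partial X\bmod P$ and $Z\mapsto\partial Z\bmod PQ$. These are surjective after inverting $t$, since $\partial(Hh)\equiv(\partial H)h\pmod H$ and $\partial H$ is invertible modulo $H$ for $H=P,PQ$.

\begin{thm}\label{thm:model}
Let $\Lambda$ be a quadratic algebra of size $r$, and assume $p>6r^2$. Let $R$ be a $\sigma$-dilatation of the completed local ring of $\Rep^{\square,m}_\Lambda\otimes A/\sigma$ at an $\F$-point. Then $R\sim\hat\cO_{M,x}$ for some $M=M(P,Q,m)$ and some $x\in M(\F)$ at which $Y\neq0$.
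\end{thm}

\subsection{Lattices of Exact Differentials}
Let $T$ be the $A$-module of polynomials of degree less than $p$. Give it the perfect pairing in which $\langle a,b\rangle$ is the coefficient of $u^{p-1}$ in $ab$.

\begin{prop}\label{prop:lattice}
Let $q_0=1,q_1,\dots,q_n\in T$, where $n\geq1$. Assume that $uq_n\in T$ and that $q_0,\dots,q_n,uq_n$ are linearly independent modulo $t$. Let $\tau_0,\dots,\tau_n$ be positive powers of $t$ which all divide $\tau:=\tau_n$, and put
\[
\cL=\{\xi\in T:\langle q_i,\xi\rangle\in\tau_iA\text{ for all }i\}.
\]
There are $P,Q$ as above, with $Q\equiv u^p\pmod\tau$, such that for $j=1$ and $j=2$ the map
\[
\Delta:\{X\in A[u]:P\mid\partial X,\ \deg X<\deg P^2Q^j\}\longrightarrow T,\qquad X\mapsto(\partial X/P)\bmod Q,
\]
has image $\cL$.
\end{prop}
\begin{proof}
Put $v=u^p$ and $\pi_i=\tau_0\cdots\tau_{i-1}$, with $\pi_0=1$. For $\mu\in\F_p^\times$ let
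\[
P=\sum_{i=0}^n\pi_iq_iv^{n-i},\qquad Q=v-\mu\tau u .
\]
Setting $q_{n+1}=0$, we have
\[
PQ=\sum_{i=0}^{n+1}\pi_iq_i^*v^{n+1-i},\qquad q_0^*=1,\quad q_i^*=q_i-\mu\frac{\tau}{\tau_{i-1}}uq_{i-1}.
\]
In particular $q^*_{n+1}=-\mu uq_n$. The elements $q_0^*,\dots,q_n^*,uq_n$ of $\F[u]/u^p$ are independent when $\mu=0$. A maximal minor detecting this is a polynomial in $\mu$ of degree at most $n\leq p-2$. So we may choose $\mu\in\F_p^\times$ such that $q_0^*,\dots,q_{n+1}^*$ are independent modulo $(t,v)$.

The ring $A\lb u\rb$ has basis $1,\dots,u^{p-1}$ over $A\lb v\rb$. Let $\mathbf c:A\lb u\rb\to A\lb v\rb$ be the coefficient of $u^{p-1}$ in this basis. This is the Cartier operator, and its kernel is $\partial A\lb u\rb$. The pairing $\mathbf c(ab)$ is perfect over $A\lb v\rb$ and extends $\langle\ ,\ \rangle$. The $q_i^*$ are part of a basis, so
\begin{equation}\label{eq:ideal}
\mathbf c\bigl(PQ\,A\lb u\rb\bigr)=I:=(\pi_iv^{n+1-i}:0\leq i\leq n+1).
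\end{equation}
For $\xi\in T$ we have $\mathbf c(P\xi)=\sum_i\pi_i\langle q_i,\xi\rangle v^{n-i}$. Hence
\begin{equation}\label{eq:member}
\mathbf c(P\xi)\in I\iff\xi\in\cL .
\end{equation}

Now add to $P$ a polynomial of smaller degree which is divisible by $t\pi_{n+1}$. This preserves \eqref{eq:member}, and it preserves \eqref{eq:ideal} by Nakayama's lemma. Such perturbations are Zariski dense among monic polynomials, and $Q$ is separable. So we may arrange that $PQ$ is separable.

By \eqref{eq:ideal} and \eqref{eq:member}, $\xi$ lies in $\cL$ exactly when $P(\xi+Q\eta)$ is a derivative for some $\eta\in A\lb u\rb$. Thus $\Delta$ has image $\cL$ if we allow all $X\in A\lb u\rb$ with $P\mid\partial X$. Multiples of $P^2Q^2$ are killed by $\Delta$, which gives the case $j=2$ by Weierstrass division. Since $P\in(t,Q)$, we also have
\[
\Delta(P^2Qh)=(-\mu\tau Ph\bmod Q)\in t\tau T\subset t\cL .
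\]
The case $j=1$ follows from Nakayama's lemma.
\end{proof}

\subsection{Quadratic Relations as a Divisibility Condition}
Fix $\Lambda$ of size $r$ and a point $(\bar a_1,\dots,\bar a_{r-1})\in\Rep^{\square,m}_\Lambda(\F)$. Put $X_0=1$ and $\bar a_0=1$, and write each relation as $\sum_{j,i}c_{ji}X_jX_i$. Let
\[
k=3r^2,\qquad\alpha_i=u^{r^2+ri},\qquad\beta_j=u^j\qquad(0\leq i,j<r).
\]
The products $\beta_j\alpha_i$ are the monomials $u^{r^2},\dots,u^{2r^2-1}$, each occurring once. Let $W$ be the module of sums $\sum w_{ji}\beta_j\alpha_i$ such that $w_{0i}=w_{i0}$ for $i\geq1$ and $\sum c_{ji}w_{ji}=0$ for each relation. These linear conditions are independent modulo $t$, so $W$ is a direct summand and its formation commutes with base change. Put
\[
V_0=A\oplus\bigoplus_iA\alpha_i,\qquad V_1=\bigoplus_jA\beta_j\oplus W.
\]
Consider the affine space of $\xi_0,\zeta_0\in M_m(V_0)$ and $\xi_1,\zeta_1\in M_m(V_1)$. Put $\bar a=\sum\bar a_i\alpha_i$ and $\bar b=\sum\bar a_j\beta_j$. Let $S_0$ be the completed local ring at $(\xi_0,\zeta_0,\xi_1,\zeta_1)=(1,\bar a,\bar b,\bar b\bar a)$, and let $J\subset S_0$ be the ideal expressing
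\begin{equation}\label{eq:div}
\zeta_1\equiv\xi_1\xi_0^{-1}\zeta_0\pmod{u^k}.
\end{equation}

\begin{lem}\label{lem:encode}
The ring $S_0/J$ is a power series ring over the completed local ring of $\Rep^{\square,m}_\Lambda$ at $(\bar a_i)$.
\end{lem}
\begin{proof}
Condition \eqref{eq:div} says that $(\xi_1,\zeta_1)$ is a left multiple of $(\xi_0,\zeta_0)$ modulo $u^k$. It is invariant under right multiplication of both rows by the formal group $\widehat\GL_{2m}$. The coefficients of $1$ and $\alpha_0$ in $(\xi_0,\zeta_0)$ form a $2m\times2m$ matrix lifting the identity. After splitting off a factor $\widehat\GL_{2m}$, we may assume that it is the identity. Then
\[
\xi_0=1+a^*,\qquad\zeta_0=a,\qquad\xi_1=b+w^*,\qquad\zeta_1=b^*+w.
\]
Here $a,a^*$ are combinations of the $\alpha_i$ with $a_0=1$ and $a_0^*=0$, the elements $b,b^*$ are combinations of the $\beta_j$, and $w,w^*$ have entries in $W$.

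Read \eqref{eq:div} modulo $u^{r^2}$ and then modulo $u^{2r^2}$. This gives $b^*=0$ and $w=ba$. Since $a$ is $u^{r^2}$ times an invertible power series, the rest of \eqref{eq:div} says $b+w^*\equiv b(1+a^*)\pmod{u^{2r^2}}$, that is, $w^*=ba^*$.

It remains to express that $ba$ and $ba^*$ have entries in $W$. The matrix $b_0$ is invertible. The condition on $ba^*$ gives $b_0a_i^*=b_ia_0^*=0$, so it is equivalent to $a^*=0$. The condition on $ba$ says that $b_i=b_0a_i$ and $b_0\sum c_{ji}a_ja_i=0$. Thus the data amount to a deformation $(a_i)$ of the given representation, together with an arbitrary $b_0\in\widehat\GL_m$.
\end{proof}

\begin{proof}[Proof (Theorem \ref{thm:model})]
We use the lattice
\[
\cL=u^kV_0+\sigma V_1+\sigma^2T.
\]
The modules $u^kV_0\subset u^kV_0\oplus V_1$ are direct summands of $T$, in degrees less than $5r^2<p-1$. Let $U_0\supset U_1$ be their orthogonal complements. Then $1$ and $u^{p-k-2}$ lie in $U_1$. On the other hand, $u^{p-k-1}$ does not lie in $U_0$ modulo $t$, since it pairs to $1$ with $u^k$. Choose a basis $q_0=1,\dots,q_n=u^{p-k-2}$ of $U_0$ containing a basis of $U_1$. Put $\tau_i=\sigma^2$ for $q_i\in U_1$, and $\tau_i=\sigma$ otherwise. This presents $\cL$ as in Proposition \ref{prop:lattice}, which provides $P$ and $Q$.

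Equations \eqref{eq:model} say that $P$ divides $\partial X$ and $\partial Z$, and that $\Delta Z\equiv(\Delta X)Y\pmod Q$. On the flat closure, the first two conditions restrict the entries of $X$ and $Z$ to the affine spaces attached to the two domains of $\Delta$, which are saturated submodules. These domains surject onto $\cL$, and so does $V_0\oplus V_1\oplus T$. All three surjections split. Hence, up to products with affine spaces, $M$ is the flat closure of
\[
(u^k\xi_0+\sigma\xi_1+\sigma^2\xi_2)Y\equiv u^k\zeta_0+\sigma\zeta_1+\sigma^2\zeta_2\pmod Q,
\]
where $\xi_2,\zeta_2,Y\in M_m(T)$. We have $Q\equiv u^p\pmod{\sigma^2}$. After translating $\zeta_2$ by a polynomial in the other variables, the equation therefore becomes $\sigma^2\zeta_2=\mathbf E$, where
\[
\mathbf E=\bigl(u^k(\xi_0Y-\zeta_0)+\sigma(\xi_1Y-\zeta_1)\bigr)\bmod u^p.
\]
Let $S$ be the power series ring over $S_0$ in the coordinates of $Y$, centered at $Y=\bar a\neq0$. We have shown that each $\sigma^2$-dilatation of $S/(\mathbf E,\sigma^2)$ is stably isomorphic to $\hat\cO_{M,x}$ for some $x\in M(\F)$ at which $Y=\bar a$.

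Since $\xi_0$ is invertible, the coefficients of $u^k,\dots,u^{p-1}$ in $\mathbf E=0$ can be solved uniquely for $Y\bmod u^{p-k}$. They define a quotient of $S$ which is a power series ring over $S_0$, and in which $Y\equiv\xi_0^{-1}\zeta_0\pmod{(\sigma,u^{p-k})}$. As $p-k\geq k$, the remaining coefficients of $\mathbf E$ generate $\sigma J$ modulo $\sigma^2$ in this quotient. Therefore
\[
S/(\mathbf E,\sigma^2)\sim S_0/(\sigma J,\sigma^2).
\]
The $\sigma^2$-dilatations of the right side are, by definition, the $\sigma$-dilatations of $S_0/(J,\sigma)$. The theorem follows from Lemmas \ref{lem:encode} and \ref{lem:dil}(1).
\end{proof}

\section{Kisin Modules and Crystalline Deformation Rings}

This section proves the following comparison.

\begin{thm}\label{thm:compare}
Let $p$ be odd, let $M=M(P,Q,m)$, let $x\in M(\F)$, and let $n\geq1$. There are $K$, an $n$-approximation $\cO$ of $A$, a Hodge type $\bv$ with weights in $\{0,1,2\}$, and $\br$ of dimension $d=3m$, such that
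\[
R^\bv_\br/t^n\sim\hat\cO_{M,x}\otimes_A\cO/t^n.
\]
If $x$ is the origin $X=Y=Z=0$, then $\br$ is absolutely irreducible.
\end{thm}

Put $s=\deg PQ$. Let $n'$ be given by Lemma \ref{lem:transplant} for the system $\mathbf F$ at $x$, with $d^2$ additional free variables.

\subsection{The Field and the Hodge Type}
Choose a finite extension $\F_q\lb y\rb$ of $A$ containing the roots of $PQ$. Enlarging its residue field, we may assume that
\begin{equation}\label{eq:q}
q-1>2s(p-1).
\end{equation}
Let $\Gamma\subset y\F_q\lb y\rb$ be the $\F_p$-span of the roots. The polynomial $\psi(u)=\prod_{\gamma\in\Gamma}(u-\gamma)$ is additive. Its derivative is a non-zero constant, of $y$-adic valuation $e_0$, say.

Let $e'$ be a large integer prime to $p-1$. Let $K'$ be the field with ring of integers $W(\F_q)[y]/(y^{e'}-p)$, so that $\cO_{K'}/p=\F_q\lb y\rb/y^{e'}$. Lift $t$ and each $\gamma\in\Gamma$ to $\cO_{K'}$, and lift $\psi$ to a monic polynomial $\tilde\psi$ without constant term. Then $\tilde\psi(u)-y$ is Eisenstein. Let $\pi$ be a root and put $K=K'(\pi)$. Thus $\pi$ is a uniformizer of $K$, the residue field is $\F_q$, and $e(K/\Q_p)=e'|\Gamma|$ is prime to $p-1$. Let $\cO$ be the ring of integers of a finite Galois extension of $\Q_p$ containing $K$.

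By additivity, $\pi+\gamma$ is a root of $\tilde\psi(u)-y$ modulo $p$. If $e'>2e_0$, Hensel's lemma gives a root $z_\gamma\equiv\pi+\gamma\pmod{y^{e'-e_0}}$. Define
\[
\tilde P=\prod_{P(\gamma)=0}(u-z_\gamma),\qquad\tilde Q=\prod_{Q(\gamma)=0}(u-z_\gamma),\qquad\Pi=\tilde P\tilde Q .
\]
We take $e'$ so large that the $z_\gamma$ are distinct and
\begin{equation}\label{eq:close}
p/\pi^{2s^2}\in t^{n'}\cO,\qquad\tilde P(u)\equiv P(u-\pi),\quad\tilde Q(u)\equiv Q(u-\pi)\pmod{t^{n'}}.
\end{equation}
In particular, $\cO$ is an $n'$-approximation of $A$.

Each $z_\gamma$ is the image of $\pi$ under a $K'$-embedding $\kappa_\gamma$ of $K$. Let $\bv$ have weights $(0,2,2)$ at $\kappa_\gamma$ if $P(\gamma)=0$, weights $(0,1,2)$ at $\kappa_\gamma$ if $Q(\gamma)=0$, and weights $(0,0,0)$ at all other embeddings. Each entry is repeated $m$ times. Our convention is that the cyclotomic character has weight $1$.

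\subsection{Background on Kisin Modules}
Let $E(u)\in W(\F_q)[u]$ be the minimal polynomial of $\pi$, let $K_\infty=K(\pi^{1/p^\infty})$, and let $\mathfrak S=W(\F_q)\lb u\rb$ with its usual Frobenius $\varphi$. To a representation of $G_{K_\infty}$ we attach the \'etale $\varphi$-module of its dual \cite{Fon90}. A Kisin module of height at most $2$ is a finite free $\mathfrak S$-module $\mathfrak M$ with a map $\varphi^*\mathfrak M\to\mathfrak M$ whose cokernel is killed by $E(u)^2$. Below, $\cO'$ is the ring of integers of a varying finite extension of $\cO[1/p]$.

\begin{fact}[{\cite[1.3.15, 2.1.5, 2.1.12, 2.1.14, 2.1.15]{Kis06}, \cite[\S2.6]{Kis08}}]\label{fact:kisin}\leavevmode
\begin{enumerate}
\item Every $G_{K_\infty}$-stable $\cO'$-lattice in a crystalline representation with weights in $[0,2]$ comes from a unique Kisin module of height at most $2$, which is free over $\mathfrak S\otimes_{\Z_p}\cO'$. The weights at an embedding $\kappa$ are the exponents of the elementary divisors of Frobenius at $u=\kappa(\pi)$, on the component indexed by $\kappa|_{W(\F_q)}$.
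\item Over the open unit disc, a Kisin module has a canonical meromorphic connection commuting with Frobenius, with poles only at the zeros of the $\varphi^i(E)$, $i\geq0$. The associated rational representation extends to a crystalline representation of $G_K$ if and only if all the poles are simple. This extension is unique and functorial.
\end{enumerate}
\end{fact}

The ring $\mathfrak S\otimes\cO'$ is a product of copies of $\cO'\lb u\rb$ indexed by the embeddings of $W(\F_q)$. For type $\bv$, Frobenius is an isomorphism on every component except the one indexed by the inclusion. A Kisin module with this property is determined by the matrix $\Phi$ of the $q$-power Frobenius on that component.

From now on, $\phi$ denotes the coefficient-linear substitution $u\mapsto u^q$. A change of basis replaces $\Phi$ by $h^{-1}\Phi\phi(h)$. In the same way, $d$-dimensional representations of $G_{K_\infty}$ over a finite local $\cO$-algebra $R$ of finite length correspond to matrices in $\GL_d(R\lp u\rp)$ up to such changes of basis.

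\subsection{Normal Forms}
In $m\times m$ blocks, put
\[
D=\begin{pmatrix}1&&\\&\tilde P^2\tilde Q&\\&&\tilde P^2\tilde Q^2\end{pmatrix},\qquad g=\begin{pmatrix}1&X&Z\\&1&Y\\&&1\end{pmatrix},
\]
where $X,Y,Z$ satisfy \eqref{eq:degrees}. Let $\bar g$ be given by $x$, let $\bar C$ be the permutation matrix of the cycle $(1\,2\cdots d)$, and put $\bar\Phi=\bar C(D\bmod\m_\cO)\bar g$. Both $\bar\Phi$ and $u^{2s}\bar\Phi^{-1}$ are integral. Let $\br_\infty$ be the associated representation of $G_{K_\infty}$, with a fixed basis.

For a complete local $\cO$-algebra $R$, let $\mathcal A(R)$ be the set of elements of $\GL_d(R\lb u\rb)\,D\,\GL_d(R\lb u\rb)$ lifting $\bar\Phi$. A \emph{normal form} is a product $CDg$, where $C\in\GL_d(R)$ lifts $\bar C$ and $g$ lifts $\bar g$. Normal forms are represented by a power series ring $S$ over $\cO$.

\begin{lem}\label{lem:normal}
For each $\Phi\in\mathcal A(R)$ there is a unique $h\in1+uM_d(\m_R\lb u\rb)$ such that $h^{-1}\Phi\phi(h)$ is a normal form.
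\end{lem}
\begin{proof}
We first show that $\Phi=C(u)Dg$ for unique $C(u)\in\GL_d(R\lb u\rb)$ and $g$ as above. Write $\Phi=h_1Dh_2$. Modulo $\m_R$, the conjugate of $h_2\bar g^{-1}$ by $D$ is integral, so $h_2\bar g^{-1}$ is block lower triangular modulo $(\m_R,u)$. Hence $h_2=bg_1$, with $b$ block lower triangular and $g_1$ block upper unipotent. The matrix $DbD^{-1}$ lies in $\GL_d(R\lb u\rb)$. Weierstrass division, applied to $Y$, $X$ and $Z$ in turn, gives a unique $g$ satisfying \eqref{eq:degrees} for which $Dg_1g^{-1}D^{-1}$ is integral. This proves the claim. By uniqueness, $C(u)$ lifts $\bar C$ and $g$ lifts $\bar g$.

We may now assume that $R$ is Artinian and argue by induction on its length. Let $I\subset\m_R$ be an ideal killed by $\m_R$, and suppose that $C(u)$ is constant modulo $I$. For $h=1+\eta$ with $\eta\in uM_d(I\lb u\rb)$, the change of basis multiplies $C(u)$ on the left by $1-\eta+\bar\Phi\phi(\eta)\bar\Phi^{-1}$ and leaves $g$ unchanged. Since $q>2s+1$, the map $\eta\mapsto\bar\Phi\phi(\eta)\bar\Phi^{-1}$ is a $u$-adic contraction of $uM_d(I\lb u\rb)$. So exactly one $\eta$ makes $C(u)$ constant.
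\end{proof}

\begin{lem}\label{lem:rigid}
Let $R$ be a finite $\cO/\m_\cO$-algebra. Suppose that $\Phi_i$ and $u^{2s}\Phi_i^{-1}$ lie in $M_d(R\lb u\rb)$ for $i=1,2$. If $h\in\GL_d(R\lp u\rp)$ satisfies $\Phi_2=h^{-1}\Phi_1\phi(h)$, then $h\in\GL_d(R\lb u\rb)$.
\end{lem}
\begin{proof}
If $h$ has a pole of order $j>0$, then $\phi(h)=\Phi_1^{-1}h\Phi_2$ gives $qj\leq j+2s$. This contradicts \eqref{eq:q}. The same argument applies to $h^{-1}$.
\end{proof}

\begin{lem}\label{lem:all}
Suppose that a lift of $\br_\infty$ to $\cO'$ extends, after inverting $p$, to a crystalline representation of type $\bv$. Then, as a deformation of $\br_\infty$, it comes from a normal form over $\cO'$.
\end{lem}
\begin{proof}
Let $\Phi$ be the matrix given by Fact \ref{fact:kisin}(1), and let $D_j$ be the product of the first $j$ diagonal entries of $D$. The description of the weights shows that $D_j$ divides every $j\times j$ minor of $\Phi$ after inverting $p$. It then does so integrally, by Weierstrass division. Also $\det\Phi$ divides a power of $E(u)$, so $\det\Phi/D_d$ is a unit. Thus $\Pi^2\Phi^{-1}$ is integral.

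By Lemma \ref{lem:rigid} we may choose the basis so that $\Phi$ lifts $\bar\Phi$, compatibly with the identification of the residual representations. Reducing modulo $\m_{\cO'}$, we see that the $j\times j$ minors generate exactly $(D_j)$. Over a local domain, a matrix all of whose ideals of minors are principal has a Smith normal form. Hence $\Phi\in\mathcal A(\cO')$, and Lemma \ref{lem:normal} applies.
\end{proof}

\subsection{The Monodromy Condition}
A point $S\to\cO'$ defines a Kisin module of height at most $2$. Call the point \emph{crystalline} if the associated rational representation extends to a crystalline representation of $G_K$. The Hodge type is then $\bv$.

\begin{prop}\label{prop:monodromy}
There is a reduced flat quotient $S^\nabla$ of $S$ whose $\cO'$-points are the crystalline points. Moreover, $S^\nabla/t^n$ is a power series ring over $\hat\cO_{M,x}\otimes_A\cO/t^n$.
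\end{prop}
\begin{proof}
Take a point $\Phi=CDg$. Let $\Theta\,du/u$ be the matrix of the connection on the distinguished component. The matrix $\Theta$ is holomorphic for $|u|<|\pi|$, and compatibility with Frobenius reads
\begin{equation}\label{eq:conn}
\Theta=\Theta_0+q\,\Phi\phi(\Theta)\Phi^{-1},\qquad\Theta_0=-u(\partial\Phi)\Phi^{-1}.
\end{equation}
The connections on the other components are pullbacks of this one by powers of $u\mapsto u^p$. If $\Pi(z)\neq0$, then \eqref{eq:conn} shows that $\Theta$ has at most a simple pole at $z$ provided that it does at $z^q$. So the point is crystalline if and only if $\Theta$ has at most simple poles at the roots of $\Pi$.

Put $\varepsilon=qu^{-1}g\phi(\Theta)g^{-1}$, which is holomorphic at these roots. By \eqref{eq:conn}, the condition is that $D\bigl((\partial g)g^{-1}-\varepsilon\bigr)D^{-1}$ has at most simple poles there. Only the blocks $(1,2)$ and $(1,3)$ impose conditions, namely
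\begin{equation}\label{eq:true}
\partial X\equiv\varepsilon_{12}\pmod{\tilde P},\qquad\partial Z-(\partial X)Y\equiv\varepsilon_{13}\pmod{\tilde P\tilde Q}.
\end{equation}

Put $\Phi_i=\phi(\Phi)\cdots\phi^{i-1}(\Phi)$. Iterating \eqref{eq:conn} gives, at each root $z$ of $\Pi$,
\begin{equation}\label{eq:series}
q\phi(\Theta)=\sum_{i\geq1}q^i\,\Phi_i\,\phi^i(\Theta_0)\,\Phi_i^{-1}.
\end{equation}
The remainder tends to zero because $\Theta$ is bounded on $|u|\leq|\pi|^q$, the matrix $\Pi^2\Phi^{-1}$ is integral, and $|\Pi(z^{q^j})|=|\pi|^s$ for $j\geq1$.

Now consider the universal normal form. The $i$th term of \eqref{eq:series} is $q^iu$ times a polynomial matrix over $S$, divided by $\prod_{j=1}^i\phi^j(\Pi)^2$. In $\cO[u]/\Pi$, the element $\phi^j(\Pi)$ divides its norm, which is a unit times $\pi^{s^2}$. Hence the $i$th term, divided by $u$, lies in $(q/\pi^{2s^2})^iM_d(S[u]/\Pi)$. It follows that $\varepsilon\bmod\Pi$ is, at every point, the specialization of a single element of $(p/\pi^{2s^2})M_d(S[u]/\Pi)$.

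Therefore \eqref{eq:true} is a system of equations $\tilde{\mathbf F}$ in $S$. Expand all polynomials in powers of $u-\pi$. By \eqref{eq:close}, $\tilde{\mathbf F}$ then agrees with $\mathbf F$ modulo $t^{n'}$. Put $S^\nabla=(S/(\tilde{\mathbf F}))^\fl$ and apply Lemma \ref{lem:transplant}.
\end{proof}

\subsection{Descent from $G_{K_\infty}$ to $G_K$}

\begin{lem}\label{lem:tame}
The $\F_p[G_{K_\infty}]$-module $\operatorname{End}(\br_\infty)$ has no subquotient $\F_p(1)$. If $x$ is the origin, then $\br_\infty$ is absolutely irreducible.
\end{lem}
\begin{proof}
Extend scalars to $\bar\F_p$. Pass to an unramified extension, of degree $j$ say, over which all Jordan--H\"older factors of $\br_\infty$ are characters. This replaces $\phi$ by $\phi^j$. The standard lattice induces a lattice in each rank one subquotient of the \'etale $\phi^j$-module. Frobenius acts on it by a unit times $u^a$, where
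\[
0\leq a\leq2s\,\frac{q^j-1}{q-1}<\frac{q^j-1}{p-1}.
\]
Inertia acts on the corresponding character by $\chi^a$, for a fixed tame character $\chi$ of order $q^j-1$. So a ratio of two such inertial characters is trivial if its order divides $p-1$. The inertial character of $\F_p(1)$ has order $p-1>1$, because $e(K/\Q_p)$ is prime to $p-1$. This proves the first assertion.

At the origin, $\bar\Phi$ is a cyclic permutation matrix times $\operatorname{diag}(u^{\lambda_1},\dots,u^{\lambda_d})$. The sequence $(\lambda_i)$ is non-decreasing and non-constant, with $0\leq\lambda_i<q-1$. Take $j=d$. The exponents $a$ are then the integers whose base $q$ digits are the cyclic shifts of this sequence. They are distinct modulo $q^d-1$ and form one orbit under multiplication by $q$. Thus inertia acts by $d$ distinct characters which Frobenius permutes transitively.
\end{proof}

The next lemma is well known; compare \cite[Lem.\ 5.4.2]{GLS15}.

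\begin{lem}\label{lem:cocycle}
Let $V$ be a finite $\F_p[G_K]$-module with no subquotient $\F_p(1)$. A continuous cocycle $c:G_K\to V$ which vanishes on $G_{K_\infty}$ is zero. In particular, $V^{G_{K_\infty}}=V^{G_K}$.
\end{lem}
\begin{proof}
Let $\hat K=K_\infty(\mu_{p^\infty})$. Since $p$ is odd, $\operatorname{Gal}(\hat K/K)=\Z_p(1)\rtimes\operatorname{Gal}(\hat K/K_\infty)$ \cite[Lem.\ 5.1.2]{Liu08}. The values of $c$ span a submodule, on which the normal subgroup $G_{\hat K}$ acts trivially. If this submodule is non-zero, let $V'$ be a simple quotient. The normal pro-$p$ group $\Z_p(1)$ acts trivially on $V'$. So $c$ induces a non-zero equivariant homomorphism $\Z_p(1)\to V'$, which is a contradiction. The last assertion is the case of coboundaries.
\end{proof}

By Lemma \ref{lem:tame}, we may apply Lemma \ref{lem:cocycle} to $\operatorname{Hom}(V_1,V_2)$ whenever the Jordan--H\"older factors of the $V_i|_{G_{K_\infty}}$ are among those of $\br_\infty$. In particular, $\br_\infty$ has at most one extension to $G_K$, over any finite coefficient field.

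\begin{lem}\label{lem:latticeGK}
At a crystalline point of $S$, the $G_{K_\infty}$-stable lattice $L$ defined by the Kisin module is $G_K$-stable.
\end{lem}
\begin{proof}
Choose a minimal $G_K$-stable lattice $L_0\supset L$. If $L_0\neq L$, there is a $G_{K_\infty}$-equivariant surjection $\lambda:L_0\to V$ onto a simple module, with $\lambda(L)=0$. The groups $G_{K_\infty}$ and $G_K$ have the same tame quotient, so $V$ extends to $G_K$. By the Brauer--Nesbitt theorem, Lemma \ref{lem:cocycle} applies to $\operatorname{Hom}(L_0/\m_{\cO'}L_0,V)$. Hence $\lambda$ is $G_K$-equivariant, and its kernel contradicts minimality.
\end{proof}

\begin{proof}[Proof (Theorem \ref{thm:compare})]
By Proposition \ref{prop:monodromy}, $S^\nabla\neq0$, so there is a crystalline point. By Lemma \ref{lem:latticeGK}, $\br_\infty$ extends to a representation $\br$ of $G_K$. The extension is unique, so it is defined over $\cO/\m_\cO$.

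Let $R_\infty$ be the profinite $\cO$-algebra representing the lifts of $\br_\infty$. Lemma \ref{lem:cocycle} shows that restriction from $G_K$ to $G_{K_\infty}$ is injective on the tangent spaces of the lifting functors. Hence $R^\bv_\br$ is a quotient of $R_\infty$.

Let $S^\square$ be the power series ring over $S$ which represents a normal form together with a basis of the associated representation, lifting the fixed basis. There is a map $\Spf S^\square\to\Spf R_\infty$. By Lemma \ref{lem:normal}, normal forms represent the quotient of $\mathcal A$ by the free action of the changes of basis which are trivial modulo $u$. So the formal group $\widehat\GL_d$ acts on $\Spf S^\square$ over $\Spf R_\infty$, by changing the basis of the Kisin module and transporting the basis of the representation.

This action is free, because the passage from \'etale $\varphi$-modules to representations is faithful. By Lemma \ref{lem:rigid} over the dual numbers, the tangent space to the orbit is exactly the kernel of the tangent map of $\Spf S^\square\to\Spf R_\infty$. Choose a formally smooth closed formal subscheme $\Spf R_1$ whose tangent space is complementary to that of the orbit. Then $\widehat\GL_d\times\Spf R_1\cong\Spf S^\square$, and $R_1$ is a quotient of $R_\infty$.

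Let $R_1^\nabla$ be the quotient of $R_1$ by the intersection of the kernels of its crystalline points. The crystalline condition is invariant under $\widehat\GL_d$. Hence the closure of the crystalline points in $\Spec S^\square$ is defined by a power series ring over $R_1^\nabla$, and also by a power series ring over $S^\nabla$. So $R_1^\nabla\sim S^\nabla$.

By Lemmas \ref{lem:all} and \ref{lem:latticeGK} and the uniqueness of $\br$, the crystalline points of $R_1$ and the $\cO'$-points of $R^\bv_\br$ define the same set of points of $R_\infty$. A reduced flat complete Noetherian local $\cO$-algebra with finite residue field embeds in the product over its $\cO'$-points. Therefore $R^\bv_\br=R_1^\nabla\sim S^\nabla$. Proposition \ref{prop:monodromy} and Lemma \ref{lem:tame} complete the proof.
\end{proof}

\section{Singularities of Deformation Rings and Pseudodeformation Rings}

\subsection{Deformation Rings}

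\begin{proof}[Proof (Theorem A)]
We may enlarge $\F$. Let $f$ have level $\ell$, and put $\sigma=t^{2\ell+1}$. By Lemma \ref{lem:dil} and Proposition \ref{prop:quadratic}, $B$ is stably isomorphic to a $\sigma$-dilatation of a completed local ring of $\Rep^{\square,m}_\Lambda\otimes A/\sigma$. We may take $r=12$, so that $6r^2=864$. Alternatively we may take $m=1$ and $r=\binom{N+\delta}{\delta}+c$. In either case Theorem \ref{thm:model} gives $B\sim\hat\cO_{M,x}$. Now apply Theorem \ref{thm:compare}.
\end{proof}

\begin{proof}[Proof (Theorem B)]
By Theorem A, it suffices to find a Jacobian germ $B$ with $B/t=\tilde Z$. Write $Z=\F\lb x_1,\dots,x_N\rb/I$, where $I=(g_1,\dots,g_c)$ and the $g_i$ are polynomials.

(1) We may assume that the $g_i$ form a regular sequence. Consider the systems $g+\lambda$, where $\lambda$ is a $c$-tuple of affine-linear forms. At a fixed point of affine $N$-space, the value and derivative of $g+\lambda$ can be prescribed freely. So the condition that $g+\lambda$ vanishes there with derivative of rank less than $c$ has codimension $c+(N-c+1)=N+1$. For $\lambda$ in a dense open set, the derivative therefore has rank $c$ at every zero. Over $\F\lp t\rp$, this open set contains a $\lambda$ with coefficients in $tA$. By the Nullstellensatz, $g+\lambda$ is then Jacobian. The ring $B=A\lb x\rb/(g+\lambda)$ is flat, and $B/t=Z$.

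(2) Apply (1) to a regular sequence of polynomials in $I$ whose length is the height of $I$.

(3) The system $g_i(x)-ty_i$ is Jacobian. Its germ $B$ is a completion of the extended Rees algebra of $I$, so $B/t$ is the completion of $\bigoplus_jI^j/I^{j+1}$. The degree zero part $Z$ is a retract.

In (2), after enlarging $\F$, the regular sequence may be taken to consist of linear combinations of the $g_i$. So in all three cases the size of the system is bounded in terms of that of $g$. This gives the assertion about $d=3$.

Finally, consider the Jacobian system
\[
z(z-t),\qquad(z-t)x_i+zy_i\quad(1\leq i\leq j).
\]
Its germ is the reduced union of $\{z=x=0\}$ and $\{z-t=y=0\}$, whose intersection is the reduced closed point. Thus $B=A\lb y\rb\times_\F A\lb x\rb$ has dimension $j+1$ and depth $1$. The difference between dimension and depth is unchanged by adding variables, by extending the residue field, and by dividing by a non-zero-divisor. The corresponding $R^\bv_\br$ therefore has $\dim R^\bv_\br-\operatorname{depth}R^\bv_\br=j$.
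\end{proof}

\subsection{Pseudodeformation Rings}
Suppose that $\br$ is absolutely irreducible, with pseudorepresentation $\bar D$. Then $\br$ and $\bar D$ have the same universal deformation ring \cite[Thm.\ 2.22]{Che14}. Hence $R^\bv_\br$ is a power series ring over the reduced flat crystalline pseudodeformation ring $R^\bv_{\bar D}$ of \cite[\S7.1]{WE18}, taken with coefficients in $\cO$.

\begin{proof}[Proof (Theorem C)]
Choose $M$ and $x$ as in the proof of Theorem A, so that $B\sim\hat\cO_{M,x}$. Apply Theorem \ref{thm:compare} to the origin of $M$. Let $H$ be the coordinate ring of $M\otimes_A\cO/t^n$, and let $\hat H$ be its completion at the origin. We obtain an absolutely irreducible $\bar D$ and an isomorphism
\[
(R^\bv_{\bar D}/t^n)\lb w\rb\cong\hat H\lb w'\rb
\]
for finite sets of variables $w,w'$.

Give $X$ and $Y$ degree $1$, and $Z$ degree $2$. Equations \eqref{eq:model} are homogeneous, so $H$ is graded, with degree zero part $\cO/t^n$. Some coordinate $y$ of $Y$ is non-zero at $x$. We have $H[1/y]=H_0[y^{\pm1}]$, where $H_0$ is the degree zero part of $H[1/y]$. Let $\mathfrak n\subset H_0$ be the maximal ideal below $x$. The completion of $H_0$ at $\mathfrak n$ is stably isomorphic to $B\otimes_A\cO/t^n$.

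The prime $\mathfrak p=H\cap\mathfrak nH[1/y]$ is homogeneous, so it is contained in the maximal ideal of the origin. Choose a prime $\mathfrak P$ of $\hat H\lb w'\rb$ over $\mathfrak p$, and let $\mathfrak q$ be its contraction to $R^\bv_{\bar D}/t^n$. All the rings involved are excellent, so the homomorphisms
\[
(H_0)_{\mathfrak n}\longrightarrow H_{\mathfrak p}\longrightarrow\hat H\lb w'\rb_{\mathfrak P}\longleftarrow(R^\bv_{\bar D}/t^n)_{\mathfrak q}
\]
are regular. Complete $\hat H\lb w'\rb_{\mathfrak P}$ and adjoin sufficiently many variables. The result receives flat local homomorphisms with geometrically regular closed fibers from both $B\otimes_A\cO/t^n$ and $(R^\bv_{\bar D}/t^n)_{\mathfrak q}$.
\end{proof}

\end{document}
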